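\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bA}{\mathbf A}\newcommand{\bB}{\mathbf B}\newcommand{\bE}{\mathbf E}
\newcommand{\bG}{\mathbf G}\newcommand{\bH}{\mathbf H}\newcommand{\bL}{\mathbf L}
\newcommand{\bN}{\mathbf N}\newcommand{\bQ}{\mathbf Q}\newcommand{\bS}{\mathbf S}
\newcommand{\bU}{\mathbf U}\newcommand{\bV}{\mathbf V}\newcommand{\bZ}{\mathbf Z}
\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}\newcommand{\cO}{\mathcal O}
\newcommand{\Fp}{\mathbb F_p}\newcommand{\T}{\mathbb T}
\newcommand{\sF}{\mathsf F}\newcommand{\sV}{\mathsf V}
\newcommand{\Rus}{R_{us}}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Res}{Res}
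\DeclareMathOperator{\ct}{ct}\DeclareMathOperator{\pr}{pr}
\newcommand{\step}[1]{\medskip\noindent$\bullet$ \emph{#1}}

\begin{document}

\title[Algebraic groups over local fields are of type I]{Algebraic groups over local fields of any characteristic are of type I}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the group of rational points of an algebraic group over an arbitrary local field is of type I. Bekka and Echterhoff obtained this for linear groups in characteristic zero; in positive characteristic it was open even for unipotent groups. We also show that a linear algebraic group over a local field of positive characteristic is CCR, or equivalently trace class, exactly when its split tori centralize its split unipotent radical.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a second countable locally compact group. By a theorem of Glimm \cite{Gl}, the irreducible unitary representations of $G$ can be classified by Borel invariants precisely when $G$ is of \textbf{type I}, which means that every factor representation of $G$ is a multiple of an irreducible one. Bekka and Echterhoff \cite{BE} established this property for linear algebraic groups over local fields of characteristic zero. They pointed out that in positive characteristic the question is open even for unipotent groups, and it is still listed as open in the June 2026 version of \cite{CC}. Our main result settles it for all algebraic groups over all local fields.

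\begin{theorem}\label{Main}
Let $k$ be a local field of any characteristic and let $\bG$ be a group scheme of finite type over $k$. Then $\bG(k)$ is of type I.
\end{theorem}

\begin{remark}
(i) In characteristic zero, Theorem~\ref{Main} follows quickly from the theorem of \cite{BE}, which we use in that case. What is new is the case of characteristic $p>0$.

(ii) In characteristic $p$, the result was known for reductive groups (Bernstein \cite{Be}) and more generally for quasi-reductive groups (Solleveld \cite{So}). The unipotent groups treated so far include algebra groups \cite{Bo}, their fixed subgroups under involutions for $p\ne2$ \cite{AD}, Heisenberg groups \cite{Ca}, and central extensions of vector groups with $k$-bilinear commutator \cite{CC}. The orbit method of \cite{Ho,EK} requires, among other things, that $p$ exceed the nilpotency class.

(iii) As in \cite{Di} and \cite{BE}, we use Mackey's theory to reach a group whose radical is of Heisenberg type. One has to stay among algebraic groups, since some topological central extensions of $\Fp((t))$ by itself are not of type I \cite{Ca,CC}. However, stabilizers of characters need not be algebraic over $k$. If $g\in k=\Fp((t))$ acts on $k^2$ by $(x,y)\mapsto(x,y+gx^p)$, the character given by the constant term of $y$ has stabilizer $\bigoplus_{0<i<p}t^i\Fp((t^p))$. We show that stabilizers always become algebraic over a subfield $\Fp((t^{p^n}))$. The key point is that every character of a split unipotent group, commutative or not, can be expressed through the Schmid--Witt residue on Witt vectors (Proposition~\ref{Char}). Descent to these subfields also underlies Kato's duality theory \cite{Ka}. It increases dimensions, so our induction runs on other invariants.

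(iv) In the last step neither a Levi decomposition nor the metaplectic group is available. We prove instead an admissibility theorem for central extensions of quasi-reductive groups by the circle (Proposition~\ref{Cover}). It starts from Bernstein's decomposition of the Hecke algebra, as in \cite{BE}, but a growth argument replaces the theory of cuspidal representations. The use of polynomial identities to bound multiplicities goes back to Kaplansky and Godement \cite{Go}.
\end{remark}

The group $G$ is \textbf{CCR} if $\pi(f)$ is compact for every irreducible unitary representation $\pi$ and every $f\in C_c(G)$. It is \textbf{trace class} if $\pi(f)$ is of trace class for all such $\pi$ and all test functions $f$. In characteristic zero, the linear algebraic groups with these properties were determined in \cite{Li} and \cite{BE}. Our second result does this in the remaining case. We write $\Rus(\bG)$ for the \textbf{split unipotent radical} of $\bG$, that is, its largest normal $k$-split unipotent subgroup.

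\begin{theorem}\label{Second}
Let $\bG$ be a smooth linear algebraic group over a local field $k$ of positive characteristic. The following are equivalent:
\begin{itemize}
\item[(i)] $\bG(k)$ is CCR;
\item[(ii)] every $k$-split torus of $\bG$ centralizes $\Rus(\bG)$;
\item[(iii)] $\bG(k)$ is trace class.
\end{itemize}
\end{theorem}

In particular, all irreducible unitary representations of a unipotent group over $k$ are admissible. This answers a question at the end of \cite{Bo} and solves \cite[Problem 5.14]{Ca}.

\section{Some preliminary results}

\subsection{Representations of group extensions}

Locally compact groups are second countable, and their representations and characters are unitary and continuous. A representation \textbf{lies over} a character $\chi$ of a subgroup if its restriction to that subgroup is a multiple of $\chi$. A representation of a totally disconnected group is \textbf{admissible} if each compact open subgroup has a finite dimensional space of fixed vectors. For such a group, being CCR, being trace class, and having only admissible irreducible representations are equivalent \cite[\S2.5]{BE}.

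\begin{theorem}\label{Mackey}
Let $N$ be a closed normal subgroup of a locally compact group $G$.
\begin{itemize}
\item[(i)] Let $N$ be abelian and let $X\subset\widehat N$ be a closed invariant set in which all $G$-orbits are locally closed. Let $\rho$ be a factor (resp.\ irreducible) representation of $G$ such that $\rho|_N$ has spectrum in $X$. Then $\rho\simeq\Ind_{G_\chi}^G\rho'$ for some $\chi\in X$ and some factor (resp.\ irreducible) representation $\rho'$ of the stabilizer $G_\chi$ lying over $\chi$. If $\rho'$ is of type I, so is $\rho$.
\item[(ii)] An irreducible representation of $G$ whose restriction to $N$ is a multiple of an irreducible representation $\tau$ has the form $\widetilde\tau\otimes\sigma$. Here $\widetilde\tau$ is a projective extension of $\tau$ to $G$ and $\sigma$ is an irreducible projective representation of $G/N$ with the opposite cocycle.
\item[(iii)] If $G/N$ is compact and $N$ is of type I (resp.\ CCR), then so is $G$.
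\end{itemize}
\end{theorem}

For (i) and (ii), see \cite[\S\S8--9]{Ma}. Item (iii) holds because $C^*(G)$ embeds in $C(G/N)\rtimes G$, which is Morita equivalent to $C^*(N)$.

\subsection{Unipotent groups and restriction of scalars}

In the rest of Section 2, $k=\Fp((t))$. By a \textbf{$k$-group} we mean a smooth affine algebraic group over $k$ whose rational points are Zariski dense. Density is automatic for connected groups, and the Zariski closure of any group of rational points is a $k$-group. We write $G=\bG(k)$, $N=\bN(k)$, and so on. We use the following standard facts; see \cite[\S2.1 and Appendix B]{CGP}, \cite[\S14.2]{Sp} and \cite[Proposition A.5.7]{Co}.

\begin{itemize}
\item[(U1)] A split unipotent group is an affine space as a variety, and its quotients are split. If it is commutative and killed by $p$, it is a vector group $\mathbb G_a^n$. If $\bZ$ is split unipotent and normal in $\bG$, then $\bG\to\bG/\bZ$ has a section as a map of varieties, so $(\bG/\bZ)(k)=G/Z$.
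\item[(U2)] If $\bE^\circ$ is unipotent, then $\bE/\Rus(\bE)$ has a compact group of points and receives no nonconstant morphism from an affine space. Thus $\Rus(\bE)$ contains every split subgroup of $\bE$, and a unipotent group generated by images of affine spaces passing through the identity is split.
\item[(U3)] For an action of $\mathbb G_m$ on $\bG$, let $\bG^+,\bG^0,\bG^-$ be the subgroups on which the weights are positive, zero and negative. Multiplication $\bG^+\times\bG^0\times\bG^-\to\bG$ is an open immersion, and an isomorphism if $\bG$ is connected and unipotent. The element $t\in k^\times$ contracts $G^+$, and $t^{-1}$ contracts $G^-$.
\end{itemize}

A subset of a topological space is \textbf{constructible} if it is a finite union of locally closed sets.

\begin{theorem}[{Bernstein--Zelevinsky \cite[Appendix]{BZ}}]\label{Constr}
Let $f\colon X\to Y$ be a morphism of algebraic varieties over a non-archimedean local field $F$. Then $f(X(F))$ is constructible for the Hausdorff topology of $Y(F)$.
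\end{theorem}

A constructible set contains a dense open subset of its closure. Hence a constructible orbit is locally closed, and a constructible subgroup is closed.

\begin{lemma}\label{Series}
Let $\bN$ be split unipotent. Put $\Gamma_1=N$, and let $\Gamma_{i+1}$ be the abstract group generated by $[N,\Gamma_i]$ and the $p$-th powers of the elements of $\Gamma_i$. Then $\Gamma_i$ is trivial for large $i$, its Zariski closure $\bN_i$ is split, and $\bN_i/\bN_{i+1}$ is a vector group which is central in $\bN/\bN_{i+1}$.
\end{lemma}

\begin{proof}
The series terminates because $N$ is nilpotent of $p$-power exponent. By density, $\bN_{i+1}$ is generated by the images of the commutator map on $\bN\times\bN_i$ and of the $p$-th power map on $\bN_i$. The rest follows by induction from (U2) and (U1).
\end{proof}

In what follows, $k'$ denotes a subfield $\Fp((t^q))$, where $q$ is a power of $p$. As $k'\cong k$, all our results apply over $k'$ as well. For an affine $k$-scheme $Y$ of finite type, we identify $Y(k)$ with the space of $k'$-points of the Weil restriction $\Res_{k/k'}Y$. By (U1) and (U2), Weil restriction preserves split unipotent groups.

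\begin{definition}
A subset of $Y(k)$ is \textbf{quasi-algebraic} if, for some $k'$, it is the set of $k'$-points of a closed subscheme of $\Res_{k/k'}Y$.
\end{definition}

A quasi-algebraic subgroup of $G$ is thus the group of points of a $k'$-group, namely its Zariski closure in $\Res_{k/k'}\bG$. Let $\delta(\bG)$ be the dimension of the maximal reductive quotient $\bG^{\rm red}$ of $\bG^\circ_{\bar k}$.

\begin{lemma}\label{Delta}
Let $\bH$ be a $k'$-subgroup of $\Res_{k/k'}\bG$. Then $\delta(\bH)\le\delta(\bG)$. If equality holds, then $\Rus(\bH)(k')\subset\Rus(\bG)(k)$.
\end{lemma}

\begin{proof}
The identification of points is induced by the canonical homomorphism $j\colon(\Res_{k/k'}\bG)_k\to\bG$, whose kernel is unipotent \cite[A.5.11]{CGP}. So $\bH^\circ_{\bar k}\to\bG^{\rm red}$ has unipotent kernel, which gives the inequality. In case of equality this map is onto, so it kills $\Rus(\bH)$. The split unipotent group $j(\Rus(\bH)_k)$ then lies in the geometric unipotent radical of $\bG$. Its $G$-conjugates generate a unipotent subgroup, which is normal by density and split by (U2).
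\end{proof}

\subsection{Functions of Witt type}

For an $\Fp$-algebra $B$, let $W_m(B)$ be the ring of Witt vectors $(w_0,\dots,w_{m-1})$, with Frobenius $\sF$, shift $\sV$ and Teichm\"uller map $[\,\cdot\,]$. Recall that $\sF\sV=\sV\sF$ and $\sV^j(u\,\sF^jw)=\sV^j(u)\,w$. Filtering by the powers of $\sV$ gives:
\begin{itemize}
\item[(W)] If $\Sigma$ generates $B$ additively, then the $\sV^j[b]$ with $b\in\Sigma$ and $0\le j<m$ generate $W_m(B)$ additively.
\end{itemize}

Let $R=(\mathbb Z/p^m)((t))$, let $\varphi$ be its endomorphism $t\mapsto t^p$, and let $\ct\colon R\to\mathbb Z/p^m$ be the constant term. The last ghost component
\[
\gamma\colon W_m(k)\to R,\qquad\gamma(w)=\sum_{j<m}p^j\,\widetilde w_j^{\,p^{m-1-j}},
\]
does not depend on the lifts $\widetilde w_j\in R$ of the $w_j$. It is a continuous ring homomorphism, and $\gamma\sF=\varphi\gamma$. Reducing successively modulo $p,p^2,\dots$ shows that $\gamma$ is injective and proper. Its image is a closed subring containing $t^{\pm p^{m-1}}$, so
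\begin{equation}\label{image}
\varphi^{m-1}(R)\subset\gamma(W_m(k)).
\end{equation}
Put $\psi_m(w)=\exp(2\pi i\,\ct(\gamma(w))/p^m)$. Then $\psi_m\circ\sF=\psi_m$ and $\psi_{m+1}(0,w_0,\dots,w_{m-1})=\psi_m(w)$.

\begin{definition}
Let $Y$ be an affine $k$-scheme of finite type. A function $Y(k)\to\T$ is of \textbf{Witt type} if it equals $\psi_m\circ f$ for some $m$ and some $f\in W_m(\cO(Y))$.
\end{definition}

These functions form a group and are preserved by pullback along morphisms. \emph{Every character of $W_m(k)$ is of Witt type.} Indeed, it extends through $\gamma$ to the self-dual group $R$, so it has the form $\exp(2\pi i\,\ct(b\gamma(w))/p^m)$ with $b\in R$. By \eqref{image}, $\varphi^{m-1}(b)=\gamma(c)$ for some $c$, and the character is $\psi_m(c\,\sF^{m-1}w)$.

Call a multi-index $\alpha\in\mathbb N^n$ \emph{primitive} if $\alpha\notin p\mathbb N^n$.

\begin{lemma}\label{Normal}
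Let $f\in W_m(\cO(Y)[x_1,\dots,x_n])$. There are $h\ge0$, a finite set $I$ of primitive multi-indices, and $c_\alpha\in W_m(\cO(Y))$ such that
\[
\psi_m(f(y,x))=\psi_m(f(y,0))\prod_{\alpha\in I}\psi_m\big(c_\alpha(y)\,\sF^h[x^\alpha]\big).
\]
If the components of $f$ satisfy $\deg_xf_j\le Dp^j$, we can arrange that $|\alpha|\le Dp^{m-1}$ for all $\alpha\in I$.
\end{lemma}

\begin{proof}
By (W), $f-f(\cdot,0)$ is a sum of terms $\sV^j[bx^\beta]$ with $b\in\cO(Y)$ and $\beta\neq0$. The vectors with $\deg_xf_j\le Dp^j$ form an additive group, so for them the same argument gives $|\beta|\le Dp^j$. Write $\beta=p^e\alpha$ with $\alpha$ primitive, and let $h$ be at least every $e$ that occurs. Then
\[
\sF^{h+j-e}\,\sV^j[bx^\beta]=\sV^j\big[b^{p^{h+j-e}}\big]\cdot\sF^h[x^\alpha],
\]
and we conclude because $\psi_m\circ\sF=\psi_m$.
\end{proof}

\begin{lemma}\label{Generate}
Let $I$ be a finite set of primitive multi-indices. The elements $\iota(x)=([x^\alpha])_{\alpha\in I}$, for $x\in k^n$, generate the group $W_m(k)^I$.
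\end{lemma}

\begin{proof}
The forms $\eta_j=\sum_{i\le j}w_i^{p^{j-i}-1}dw_i$, for $0\le j<m$, are a basis of the invariant $1$-forms on $W_m$. Indeed, over $\mathbb Z$ the form $p^j\eta_j$ is the differential of the $j$-th ghost component. The pullback of $\eta_j$ under $x\mapsto[x^\alpha]$ is
\[
x^{p^j\alpha}\sum_i\alpha_i\,\frac{dx_i}{x_i}.
\]
As the $\alpha$ are primitive, these forms are nonzero and have distinct exponents $p^j\alpha$, so they are linearly independent. Hence the images of the differentials of $\iota$ at the points of $k^n$, translated to the origin, span the Lie algebra of $W_m^I$. For some $r$, the map $(x^{(1)},\dots,x^{(r)})\mapsto\sum\iota(x^{(i)})$ is therefore a submersion at a rational point, and the subgroup generated by $\iota(k^n)$ is open. This subgroup is mapped onto itself by the contracting automorphism $(w_\alpha)\mapsto([t^{|\alpha|}]w_\alpha)$, so it is the whole group.
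\end{proof}

\begin{proposition}\label{Vanish}
Let $\Phi$ be a function of Witt type on $Y(k)\times k^n$. The set of $y\in Y(k)$ for which $\Phi(y,\cdot)$ is constant is quasi-algebraic.
\end{proposition}

\begin{proof}
By Lemmas \ref{Normal} and \ref{Generate}, this set is defined by the conditions
\[
\ct\gamma\big(c_\alpha(y)\,\sF^hw\big)=0\qquad(\alpha\in I,\ w\in W_m(k)).
\]
Put $q=p^{h+m-1}$, $k'=\Fp((t^q))$ and $R'=(\mathbb Z/p^m)((t^q))$. Let $\pr\colon R\to R'$ be the $R'$-linear map which deletes the powers $t^i$ with $q\nmid i$. For $x\in R$, we have $\ct(xR')=0$ if and only if $\pr(x)=0$. By \eqref{image}, the ring $\gamma(\sF^hW_m(k))$ contains $R'$. So we may replace $\ct$ by $\pr$ in the conditions above. It remains to show that, for each $f\in W_m(\cO(Y))$, the equation $\pr\gamma(f(y))=0$ is Zariski closed over $k'$.

Let $B'$ be the ring of $k'$-valued functions on $Y(k)$ which are regular on $\Res_{k/k'}Y$. The components of $f$ lie in the ring $\sum_{i<q}t^iB'$. By (W), $f$ is a sum of terms $\sV^j[t^ib]$ with $b\in B'$. We have
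\[
\gamma(\sV^j[t^ib])=t^{ip^{m-1-j}}\gamma(\sV^j[b]),
\]
and $\gamma(\sV^j[b])$ takes its values in $R'$. Hence $\pr\gamma(f)=\sum_lr_l\,\gamma(g_l)$ with $r_l\in R'$ and $g_l\in W_m(B')$. By \eqref{image} for $k'$, there are $u_l\in W_m(k')$ with $\varphi^{m-1}(r_l)=\gamma(u_l)$. Thus
\[
\varphi^{m-1}(\pr\gamma(f))=\gamma(g),\qquad g=\sum_lu_l\,\sF^{m-1}g_l\in W_m(B').
\]
Since $\varphi$ and $\gamma$ are injective, our equation says that the components of $g$ vanish at $y$.
\end{proof}

\subsection{Characters of unipotent groups}

A character of $Z=\bZ(k)$ need not be trivial on the rational points of the derived group of $\bZ$. Nevertheless, the following holds.

\begin{proposition}\label{Char}
If $\bZ$ is split unipotent, every character $\chi$ of $Z$ is of Witt type.
\end{proposition}

\begin{proof}
We use induction on $\dim\bZ$. Choose a split normal subgroup $\bZ_1$ with $\bZ/\bZ_1\cong\mathbb G_a$, and a section $s\colon\mathbb G_a\to\bZ$ with $s(0)=e$. Since $(z,x)\mapsto zs(x)$ is an isomorphism of varieties $\bZ_1\times\mathbb G_a\to\bZ$, it suffices to show that $u=\chi\circ s$ is of Witt type. By induction, the function
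\[
\omega(x,y)=u(x)u(y)u(x+y)^{-1}=\chi\big(s(x)s(y)s(x+y)^{-1}\big)
\]
equals $\psi_m\circ f$ for some $f\in W_m(k[x,y])$. Choose $D\ge1$ with $\deg f_j\le Dp^j$ for all $j$. For $r\ge1$, consider
\[
\Phi_r(x_1,\dots,x_r)=\frac{u(x_1)\cdots u(x_r)}{u(x_1+\dots+x_r)}=\prod_{i<r}\omega(x_1+\dots+x_i,\,x_{i+1}).
\]
The degree bounds are preserved by linear substitutions and by sums of Witt vectors. So Lemma~\ref{Normal} gives characters $\Psi_\alpha$ of $W_m(k)$ such that
\[
\Phi_r(x)=\prod_\alpha\Psi_\alpha([x^\alpha]),
\]
where $\alpha$ runs over the primitive multi-indices with $|\alpha|\le Dp^{m-1}$. By Lemma~\ref{Generate}, the $\Psi_\alpha$ are determined by $\Phi_r$. Since $\Phi_r$ is symmetric, $\Psi_\alpha$ depends only on the orbit $O$ of $\alpha$ under permutations. Hence $\Phi_r(x)$ is a function of the Witt vectors $\sum_{\alpha\in O}[x^\alpha]$. Their components are symmetric polynomials of degree at most $d=Dp^{2m-2}$, hence polynomials in the first $d$ elementary symmetric functions. Note that $d$ does not depend on $r$.

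It follows that $u(x_1)\cdots u(x_r)$ depends only on the element $\prod_i(1-x_iT)$ of the multiplicative group
\[
\Lambda=1+T\,k[T]/(T^{d+1}).
\]
Here tuples of different lengths are compared by adding zeros. Let $\Lambda'$ be the set of all such products. It is a subgroup, as $\Lambda$ has finite exponent, and we get a homomorphism $\Theta\colon\Lambda'\to\T$ with $\Theta(1-xT)=u(x)$.

The map $k^d\to\Lambda$, $x\mapsto\prod(1-x_iT)$, is a local homeomorphism at every point with distinct coordinates. So $\Lambda'$ is open and $\Theta$ is continuous. The contracting automorphism $T\mapsto tT$ maps $\Lambda'$ onto itself, so $\Lambda'=\Lambda$. Finally, $\Lambda$ is isomorphic as an algebraic group to a product of Witt groups \cite[Ch.~V, no.~16]{Se}. Thus $\Theta$, and hence $u$, is of Witt type.
\end{proof}

\begin{corollary}\label{Family}
Let $\bZ$ be split unipotent, $\chi$ a character of $Z$, and $f\colon Y\times\mathbb G_a^n\to\bZ$ a morphism of schemes. Assume that $\xi(y)=\chi(f(y,\cdot))$ is a character of $k^n$ for every $y\in Y(k)$. Then $\xi^{-1}(1)$ is quasi-algebraic, and $\xi(Y(k))$ is constructible in $\widehat{k^n}$.
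\end{corollary}

\begin{proof}
The first claim follows from Propositions \ref{Char} and \ref{Vanish}. For the second, identify $v\in k^n$ with the character $x\mapsto\psi_1(v\cdot x)$. The graph of $\xi$ consists of the pairs $(y,v)$ for which $\chi(f(y,x))\psi_1(-v\cdot x)$ is constant in $x$, so it is quasi-algebraic too. Now apply Theorem~\ref{Constr}, over $k'$, to its projection to $k^n$.
\end{proof}

\subsection{Growth and polynomial identities}

For a subspace $E$ of an algebra, $E^n$ denotes the span of the products of $n$ elements of $E$.

\begin{proposition}\label{PI}
Let $\cB$ be a prime unital complex algebra which is the union of an increasing sequence of subspaces $\cB_n$ with $\cB_m\cB_n\subset\cB_{m+n}$. Let $D,E_1,\dots,E_s$ be finite dimensional subspaces, where each $E_j$ contains $1$ and consists of commuting elements. Assume that, for some integer $c$,
\[
\cB_n\subset\sum_jD\,E_j^{cn}\qquad\text{for all }n\ge1.
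\]
Then $\cB$ satisfies the standard polynomial identity of some degree.
\end{proposition}

\begin{proof}
Let $\cC_j$ be the commutative algebra generated by $E_j$. Define the \emph{degree} of a left $\cB$-module as the largest Krull dimension of its finitely generated $\cC_j$-submodules, for all $j$. Let $d$ be the least degree of a nonzero left ideal, and let $M$ be a cyclic left ideal of degree $d$. Below, $\mathfrak p$ runs over the primes of $\cC_j$ with $\dim\cC_j/\mathfrak p=d$.

Let $X$ be a $\cC_j$-module of Krull dimension at most $d$, generated by a finite dimensional subspace $X_0$. By the theory of Hilbert polynomials,
\[
e(X)=\lim_{n\to\infty}d!\,n^{-d}\dim_{\mathbb C}(E_j^nX_0)
\]
is an integer independent of $X_0$. It is nonzero exactly when $X$ has Krull dimension $d$, and $e(X)=\sum_{\mathfrak p}\operatorname{length}(X_{\mathfrak p})\,e(\cC_j/\mathfrak p)$. For a $\cB$-module $Y$ of degree at most $d$, put
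\[
\mu(Y)=\sum_j\sum_{\mathfrak p}\operatorname{length}(Y_{\mathfrak p})\,e(\cC_j/\mathfrak p)=\sum_j\sup_Xe(X)\in\mathbb N\cup\{\infty\},
\]
where $X$ runs over the finitely generated $\cC_j$-submodules of $Y$. Then $\mu$ is additive in exact sequences. By the choice of $d$, a left ideal with $\mu=0$ is zero.

\step{First step:} there is a constant $C$ such that every cyclic module $\cB v$ of degree at most $d$ satisfies
\begin{equation}\label{mu}
\mu(\cB v)\le C\sum_ie(\cC_iv).
\end{equation}
Choose $b$ with $E_j\subset\cB_b$ for all $j$. A finite dimensional subspace $X_0$ of $\cB v$ lies in some $\cB_lv$, and then
\[
E_j^nX_0\subset\cB_{bn+l}\,v\subset\sum_iD\,E_i^{c(bn+l)}v.
\]
Hence $e(\cC_jX_0)\le(bc)^d\dim D\cdot\sum_ie(\cC_iv)$, which proves \eqref{mu}.

\step{Second step:} the module $\cB$ has degree $d$, and $\mu(\cB)<\infty$.

By \eqref{mu}, $\mu(M)<\infty$. So only finitely many $M_{\mathfrak p}$ are nonzero, and they have finite length. For each $j$, a product $\mathfrak a_j$ of powers of the corresponding primes of $\cC_j$ kills all the $M_{\mathfrak p}$. For every $m$ and every $v\in M^{\oplus m}$, the module $(\cC_jv)_{\mathfrak p}$ is then a quotient of $(\cC_j/\mathfrak a_j)_{\mathfrak p}$, so $e(\cC_jv)\le e(\cC_j/\mathfrak a_j)$. By \eqref{mu}, the integers $\mu(\cB v)$ are bounded independently of $m$ and $v$.

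Choose $m$ and $v$ with $\mu(\cB v)$ maximal, and let $\mathfrak l$ be the annihilator of $v$. For $w\in M$, the kernel of the projection $\cB(v,w)\to\cB v$ is isomorphic to the left ideal $\mathfrak lw$. By maximality $\mu(\mathfrak lw)=0$, so $\mathfrak lw=0$. Thus $\mathfrak lM=0$, and $\mathfrak l=0$ because $\cB$ is prime. So $\cB\cong\cB v$, as required.

\step{Third step:} conclusion.

Localize $\cB$ as a left $\cC_j$-module. Only finitely many $\cB_{\mathfrak p}$ are nonzero, they have finite length, and $\cB$ acts on them by right multiplication. If $x$ acts as zero on all of them, then $\mu(\cB x)=0$, so $x=0$. Hence $\cB^{\rm op}$ embeds in a finite product of endomorphism rings of finitely generated modules over commutative rings. Each of these is a quotient of a subring of a matrix ring over a commutative ring, so the Amitsur--Levitzki theorem applies.
\end{proof}

\subsection{Covering groups of quasi-reductive groups}

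Let $\bL$ be a connected $k$-group which is \textbf{quasi-reductive}, that is, $\Rus(\bL)=1$. Let $\bS$ be a maximal split torus and $M$ its centralizer in $L$. The group $M/S$ is compact \cite{So}, so there is a proper homomorphism $\nu\colon M\to X_*(\bS)\otimes\mathbb R$ with $\nu(\lambda(t))=\lambda$ for all cocharacters $\lambda$. Fix a closed Weyl chamber and let $M^+$ be its inverse image under $\nu$. Let $U^+$ and $U^-$ be the corresponding opposite unipotent subgroups.

The facts on which Bernstein's argument rests (compare \cite[\S2.6]{BE}) were extended from reductive groups \cite{BT} to this setting by Solleveld; see \cite[Theorems 1, 3 and 5, and \S3]{So}.

\begin{theorem}[Bruhat--Tits, Solleveld]\label{Cartan}
There is a compact open subgroup $K_0$ of $L$ with $L=K_0M^+K_0$. It has arbitrarily small open normal subgroups $K$ such that
\begin{itemize}
\item[(i)] $K=K^+K^-$, where $K^+=K\cap U^+$ and $K^-=K\cap MU^-$;
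\item[(ii)] $zK^+z^{-1}\subset K^+$ for $z\in M^+$, and $a^{-1}K^-a\subset K^-$ for $a\in S\cap M^+$.
\end{itemize}
\end{theorem}

Here $K_0$ is the stabilizer of a special vertex, and (ii) reflects the fact that $K\cap U^\pm$ is a product of filtration subgroups of root groups. The theorem implies that a closed subgroup of $L$ which contains all conjugates of $S$ is cocompact.

\begin{proposition}\label{Cover}
Let $\bL$ be a $k$-group with $\Rus(\bL)=1$. Let $L_1$ be an open subgroup of $L$ which contains the points of every split torus. Let $\widetilde L$ be a topological central extension of $L_1$ by $\T$ in which the inverse image of each split torus is commutative. Then every irreducible representation $(\sigma,\mathcal H)$ of $\widetilde L$ has finite multiplicities on the inverse image of every compact open subgroup of $L_1$.
\end{proposition}

\begin{proof}
The restriction of $\sigma$ to an open normal subgroup of finite index is a finite sum of irreducible representations. So we may assume that $\bL$ is connected, and we use the notation above. Embed $\bL$ in some $GL_n$ so that $K_0\subset GL_n(\Fp[[t]])$, and put $\ell(g)=\log_p\max(\|g\|,\|g^{-1}\|)$. This function is subadditive and $K_0$-bi-invariant, and $\ell(\lambda(t))$ dominates a norm of $\lambda\in X_*(\bS)$.

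\step{First step:} a decomposition of $L_1$.

Let $\lambda_1,\dots,\lambda_r\in X_*(\bS)$ generate the Weyl chamber as a cone. Put $a_i=\lambda_i(t)$ and $\Omega=\nu^{-1}(\sum_i[0,1]\lambda_i)$. This is a compact subset of $M^+$ containing the $a_i$. For $z\in M^+$, write $\nu(z)$ as a nonnegative combination of linearly independent $\lambda_i$ and take integer parts. We obtain
\[
z=\omega\prod_ia_i^{n_i},\qquad\omega\in\Omega,\quad n_i\ge0,\quad\sum_in_i\le C(\ell(z)+1),
\]
with $C$ independent of $z$. For $u\in K_0$, put $b_{u,i}=u^{-1}a_iu\in L_1$. If $g=u'zu\in L_1$ with $u',u\in K_0$ and $z\in M^+$, then $\ell(g)=\ell(z)$ and
\begin{equation}\label{decomp}
g=x\prod_ib_{u,i}^{n_i},\qquad x=u'\omega u\in L_1\cap K_0\Omega u.
\end{equation}
The compact set $X=L_1\cap K_0\Omega K_0$ contains all these elements $x$ and $b_{u,i}$.

\step{Second step:} lifting small subgroups.

The inverse image in $\widetilde L$ of a compact open subgroup has a finite dimensional representation in which $\T$ acts by its identity character. An open subgroup acts by scalars in it, because Lie groups have no small subgroups. So the extension has a continuous homomorphic section $s$ over some compact open subgroup. Denote by $\tilde x$ any lift of $x$. For all $y$ close enough to $e$, we have
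\begin{equation}\label{equiv}
\tilde x\,s(y)\,\tilde x^{-1}=s(xyx^{-1})\qquad\text{for all }x\in X\cup X^{-1}.
\end{equation}
Indeed, on a small subgroup the quotient of the two sides is a character of $y$, and by compactness it is uniformly close to $1$.

Fix $K$ as in Theorem~\ref{Cartan}, so small that \eqref{equiv} holds for $y\in K$. For a closed subgroup $J\subset K$, let $e_J$ be the projection onto the $s(J)$-fixed vectors. A finite dimensional representation of a compact open subgroup of $\widetilde L$ is trivial on $s(K)$ once $K$ is small. So it suffices to prove that $e_K\mathcal H$ is finite dimensional. We may assume that $e_K\ne0$.

\step{Third step:} the Hecke algebra.

Put $T(\tilde g)=e_K\sigma(\tilde g)e_K$. Up to a scalar, this operator depends only on $KgK$. The operators $T(\tilde g)$ span an algebra $\cB$ with unit $e_K$. As $\sigma$ is irreducible, $\cB$ is weakly dense in the algebra of bounded operators on $e_K\mathcal H$; in particular, it is prime. Let $\cB_n$ be the span of the $T(\tilde g)$ with $\ell(g)\le n$. Then $\cB_m\cB_n\subset\cB_{m+n}$.

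For $u\in K_0$, put $K_u^\pm=u^{-1}K^\pm u$, so that $e_K=e_{K_u^+}e_{K_u^-}$. Let $x\in L_1\cap K_0\Omega u$, and let $b$ be a product of elements $b_{u,i}$. Theorem~\ref{Cartan}(ii) and \eqref{equiv}, applied to one factor of $b$ at a time, give
\[
\tilde x\,s(K_u^+)\,\tilde x^{-1}\subset s(K),\qquad\tilde b^{-1}s(K_u^-)\,\tilde b\subset s(K_u^-).
\]
Therefore
\[
T(\tilde x)T(\tilde b)=e_K\sigma(\tilde x)\,e_{K_u^+}e_{K_u^-}\,\sigma(\tilde b)e_K=T(\tilde x\tilde b).
\]
This applies in particular to $x=b_{u,i}$. For fixed $u$, the lifts $\tilde b_{u,i}$ commute by assumption, so the operators $T(\tilde b_{u,i})$ commute. Let $E_u$ be their span together with $e_K$. Let $D$ be the span of the $T(\tilde x)$ for $x\in X$, which is finite dimensional. After changing $g$ within $gK$, we may take $u$ in \eqref{decomp} from a finite set of representatives of $K_0/K$. Thus $\cB_n\subset\sum_uD\,E_u^{cn}$ for a suitable $c$, with a finite sum.

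By Proposition~\ref{PI}, $\cB$ satisfies a standard identity. This identity is multilinear, so by weak density it holds for all bounded operators on $e_K\mathcal H$. Hence $\dim e_K\mathcal H<\infty$.
\end{proof}

\subsection{Groups with a radical of Heisenberg type}

\begin{definition}
A \textbf{triple} $(\bG,\bZ,\chi)$ consists of a $k$-group $\bG$, a normal split unipotent subgroup $\bZ$, and a $G$-invariant character $\chi$ of $Z$. Put $\bN=\Rus(\bG)$. The triple is a \textbf{Heisenberg triple} if $\bN/\bZ$ is a vector group and
\[
E=\{n\in N:\chi([n,N])=1\}
\]
is compact modulo $Z$. The case $\bN=\bZ$ is allowed.
\end{definition}

\begin{proposition}\label{Heis}
Let $(\bG,\bZ,\chi)$ be a Heisenberg triple. Every irreducible representation $\pi$ of $G$ lying over $\chi$ is admissible. Consequently, every factor representation lying over $\chi$ is of type I.
\end{proposition}

\begin{proof}
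The representations lying over $\chi$ are those of a quotient of $C^*(G)$, and the first claim says that this quotient is CCR. So only the first claim needs proof.

A bar denotes images in $G/\ker\chi$. Put $V=N/Z$ and $\beta(n,n')=\chi([n,n'])$, a $G$-invariant bicharacter of $V$. The group $\bar Z$ is finite, since $Z$ has finite exponent. So the center $\bar E$ of $\bar N$ is compact. By Theorem~\ref{Mackey}(i), $\pi=\Ind_{G_\theta}^G\pi_\theta$, where $\theta$ is a character of $\bar E$ extending $\chi$ and $\pi_\theta$ is irreducible and lies over $\theta$. The stabilizer $G_\theta$ is open and contains $N$.

\step{First step:} the representation of $N$.

By Corollary~\ref{Family}, the homomorphism $V\to\widehat V$ defined by $\beta$ has constructible, hence closed, image. So $\beta$ identifies $N/E$ with its dual. By the Stone--von Neumann--Mackey theorem \cite[\S3]{BK}, all representations of $N$ lying over $\theta$ are multiples of a single irreducible representation $\tau$.

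This representation is admissible. Let $J\subset N$ be a compact open subgroup and $e_J$ the projection onto its fixed space $\tau^J$. Conjugation by $J$ shows that $e_J\tau(n)e_J=0$ unless $\beta(J,n)=1$, and this condition confines $n$ to finitely many cosets of $JE$. So the operators $e_J\tau(n)e_J$ span a finite dimensional space. As $\tau$ is irreducible, $\dim\tau^J<\infty$.

\step{Second step:} if $\bS$ is a split torus of $\bG$, then $S\subset G_\theta$, and $\tau$ extends to an ordinary representation of $S\ltimes N$.

Choose a cocharacter $\lambda$ of $\bS$ which has the same centralizer in $\bN$ as $\bS$. Decompose $N$, $Z$ and $V$ as in (U3). Invariance under $\lambda(t)$ gives
\[
\chi(Z^\pm)=1,\qquad\beta(N^+,N^0N^+)=\beta(N^-,N^0N^-)=1.
\]
So $\bar N^\pm$ maps isomorphically onto $V^\pm$ and commutes with $\bar N^0$, and $\bar N^0$ is the inverse image of $V^0$ in $\bar N$. Thus $\bar N=\bar N^+\times\bar N^0\times\bar N^-$ as a space. The group $E/Z$ is compact and normalized by $\lambda(t)$, so it lies in $V^0$. Hence $\bar E\subset\bar N^0$, and $S$ fixes $\theta$.

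Let $P^0$ be a maximal abelian subgroup of $\bar N^0$. Then $P=\bar N^+P^0$ is a closed abelian normal subgroup of $\bar N$ containing $\bar E$. It is its own centralizer. Indeed, if $n^+n^0n^-$ centralizes $P$, then $n^-$ is central in $\bar N$, hence trivial, and $n^0\in P^0$. Extend $\theta$ to a character $\theta_P$ of $P$ which is trivial on $\bar N^+$. Since $\chi$ is faithful on $\bar Z$, the stabilizer of $\theta_P$ in $\bar N$ is $P$. So $\Ind_P^{\bar N}\theta_P$ is irreducible, and hence equivalent to $\tau$. The pair $(P,\theta_P)$ is $S$-invariant, and $\Ind_{S\ltimes P}^{S\ltimes\bar N}(1\otimes\theta_P)$ is the required extension.

\step{Third step:} conclusion.

Put $\bL=\bG/\bN$ and $L_1=G_\theta/N$. Then $\Rus(\bL)=1$, and every split torus of $\bL$ is the isomorphic image of a split torus of $\bG$. So $L_1$ contains the points of all split tori, and it has finite index in $L$ by Theorem~\ref{Cartan}.

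Write $\pi_\theta=\widetilde\tau\otimes\sigma$ as in Theorem~\ref{Mackey}(ii), and view $\sigma$ as a representation of the central extension of $L_1$ by $\T$ defined by its cocycle. By the second step, the operators $\widetilde\tau(s)$, for $s$ in a split torus, commute with each other. Hence so do the operators $\sigma(s)$, and Proposition~\ref{Cover} applies.

Let $K$ be a compact open subgroup of $G_\theta$. The $K$-fixed vectors of $\pi_\theta$ are the intertwining operators from the dual of the finite dimensional space $\tau^{K\cap N}$ to $\sigma$, for the inverse image of $KN/N$. By Proposition~\ref{Cover}, they form a finite dimensional space. So $\pi_\theta$ is admissible. Since $G_\theta$ has finite index, $\pi$ is admissible too.
\end{proof}

\section{Proofs}

\subsection{Proof of Theorem~\ref{Main}}\label{ProofMain}

The group $\bG$ has a normal affine subgroup scheme $\bG_1$ such that $\bG/\bG_1$ is proper \cite[Theorem 2]{Br}. The image of $\bG(k)$ in the compact group $(\bG/\bG_1)(k)$ is closed, being open in characteristic zero and constructible in characteristic $p$. So $\bG_1(k)$ is cocompact, and by Theorem~\ref{Mackey}(iii) we may assume that $\bG$ is affine. In characteristic zero we are done by \cite{BE}. In characteristic $p$, restriction of scalars allows us to take $k=\Fp((t))$, and we may replace $\bG$ by the Zariski closure of $\bG(k)$. It now suffices to prove the following claim and to take $\bZ$ trivial.

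\medskip
\noindent\textbf{Claim.} \emph{For every triple $(\bG,\bZ,\chi)$, every factor representation $\rho$ of $G$ lying over $\chi$ is of type I.}
\medskip

Let $\bN=\Rus(\bG)$, and let $\Gamma_i$ and $\bN_i$ be as in Lemma~\ref{Series}. The \emph{length} of the triple is the least $c\ge0$ with $\Gamma_{c+1}\subset Z$. We argue by induction on $(\delta(\bG),c)$ in lexicographic order, for all fields isomorphic to $\Fp((t))$ at once. If $c=0$, Proposition~\ref{Heis} applies. Assume that $c\ge1$.

\step{First reduction step:} an abelian normal subgroup of $G/\ker\chi$.

Put $\bB=\bN_c\bZ$. This is a normal subgroup of $\bG$, and $\bB/\bZ$ is a vector group which is central in $\bN/\bZ$. So
\[
\beta\colon N\times B\to\T,\qquad\beta(n,b)=\chi([n,b]),
\]
is a $G$-invariant bicharacter. It satisfies $\beta(n,b)^p=\beta(n,b^p)=1$, and therefore $\beta(\Gamma_2,B)=1$. Let
\[
E=\{b\in B:\beta(b,B)=1\}.
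\]
This is a normal subgroup of $G$ containing $Z$, and $E/\ker\chi$ is abelian. Apply Corollary~\ref{Family} to $f(b,x)=[b,s(x)]$, where $s$ is a section of $\bB\to\bB/\bZ$. It shows that $E=\bE(k')$ for some $k'$ and some normal unipotent $k'$-subgroup $\bE$ of $\bG'=\Res_{k/k'}\bG$.

Put $\bA=\Rus(\bE)$ and $A=\bA(k')$. Then $\bA$ is normal in $\bG'$ and contains $\bZ'=\Res_{k/k'}\bZ$. By (U1) and (U2), $\bA/\bZ'$ is a vector group and $E/A$ is compact. Moreover,
\begin{equation}\label{drop}
\Gamma_c\subset A\qquad\text{if }c\ge2.
\end{equation}
Indeed, in this case $\Gamma_c\subset B\cap\Gamma_2\subset E$, and the Zariski closure of $\Gamma_c$ in $\Res_{k/k'}\bN$ is split by Lemma~\ref{Series}.

\step{Second reduction step:} passage to a stabilizer.

The characters of $A$ which extend $\chi$ form a closed $G$-invariant subset $X$ of the dual of $A/\ker\chi$. For $\chi'\in X$ we have $X=\chi'\cdot\widehat{A/Z}$. Let $s$ now be a section of $\bA\to\bA/\bZ'$. Apply Corollary~\ref{Family}, over $k'$, to the character $\chi'$ and the morphism
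\[
f\colon\bG'\times\bA/\bZ'\to\bA,\qquad f(g,x)=g^{-1}s(x)\,g\,s(x)^{-1}.
\]
Here $\xi(g)=(g\cdot\chi')\chi'^{-1}$. So the orbit of $\chi'$ is constructible, hence locally closed, and the stabilizer of $\chi'$ is quasi-algebraic.

By Theorem~\ref{Mackey}(i), $\rho\simeq\Ind_H^G\rho'$, where $H$ is the stabilizer of some $\chi'\in X$ and $\rho'$ is a factor representation lying over $\chi'$. We have $H=\bH(k'')$ for a subfield $k''=\Fp((t^{p^n}))$ of $k'$ and a $k''$-subgroup $\bH$ of $\Res_{k/k''}\bG$. Thus
\[
(\bH,\ \Res_{k'/k''}\bA,\ \chi')
\]
is a triple over $k''$. It remains to show that $\rho'$ is of type I.

\step{Third reduction step:} the new triple is simpler.

By Lemma~\ref{Delta}, $\delta(\bH)\le\delta(\bG)$. If the inequality is strict, the induction hypothesis applies. Otherwise, the same lemma shows that $N_H=\Rus(\bH)(k'')$ is contained in $N$.

If $c\ge2$, it follows from \eqref{drop} that the new triple has length at most $c-1$, and the induction hypothesis applies again.

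If $c=1$, then $B=N$ and $\beta(N,A)=1$. So $N\subset H$, and hence $N_H=N$. Since $[N,N]\subset Z$, the characters $\chi'$ and $\chi$ define the same bicharacter of $N$. Its radical $E$ is compact modulo $A$, and $N/A$ is commutative and killed by $p$. So the new triple is a Heisenberg triple, and $\rho'$ is of type I by Proposition~\ref{Heis}. \qed

\subsection{Proof of Theorem~\ref{Second}}

Conditions (i) and (iii) are equivalent because $\bG(k)$ is totally disconnected. The field $k$ is a finite separable extension of $\Fp((t))$. The proofs of Section~2 use the special form of $k$ only in the results on Witt vectors and characters, so we may use (U1)--(U3), Lemma~\ref{Series} and Theorem~\ref{Cartan} over $k$. We may also assume that $G$ is Zariski dense in $\bG$. Put $\bN=\Rus(\bG)$.

\step{First step:} if $\bG^\circ$ is unipotent, then $G$ is CCR.

By restriction of scalars we may take $k=\Fp((t))$. We show that, for a triple with $\delta(\bG)=0$, every irreducible representation $\rho$ lying over $\chi$ is admissible. We follow the induction of Subsection~\ref{ProofMain}, in which $\delta$ now stays equal to $0$. By Proposition~\ref{Heis}, we only need to check that $\rho=\Ind_H^G\rho'$ is admissible when $\rho'$ is.

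On $N$, the map $\xi$ of the second reduction step is the homomorphism $n\mapsto\beta(n^{-1},\cdot)$. Its image is closed by Corollary~\ref{Family}. So $N\cdot\chi'$ is closed. As $G/N$ is compact, the orbit $G\cdot\chi'\cong G/H$ is closed too.

Let $K$ be a compact open subgroup of $G$. A $K$-fixed vector of $\rho$ is supported on the cosets $gH$ for which $g\cdot\chi'$ is trivial on $K\cap A$. These cosets form a compact set, hence a finite union of double cosets $Kg_iH$. The vector is determined by its values at the $g_i$, and these are fixed by the open subgroups $H\cap g_i^{-1}Kg_i$ of $H$. So $\rho$ is admissible.

\step{Second step:} (ii) implies (i).

Let $\bH$ be the normal subgroup of $\bG$ generated by the split tori. By (ii), it centralizes $\bN$. The group $\bZ=\Rus(\bH)$ is normal in $\bG$, so it lies in $\bN$ and is central in $\bH$. Every irreducible representation of $H$ therefore lies over a character $\chi$ of $Z$. Separable restriction of scalars commutes with $\Rus$, so $(\bH,\bZ,\chi)$ gives a Heisenberg triple over $\Fp((t))$. By Proposition~\ref{Heis}, $H$ is CCR.

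By the first step, $H\times N$ is CCR as well. Its image $HN$ in $G$ is normal. It is closed by Theorem~\ref{Constr}, and cocompact by Theorem~\ref{Cartan} applied to $\bG^\circ/\bN$. So $G$ is CCR by Theorem~\ref{Mackey}(iii).

\step{Third step:} (i) implies (ii).

Suppose that (ii) fails. Then some cocharacter $\lambda$ of $\bG$ acts nontrivially on one of the groups $\bV=\bN_i/\bN_{i+1}$ of Lemma~\ref{Series}. The CCR property passes to quotients, so we may replace $\bG$ by $\bG/\bN_{i+1}$. We use the notation of (U3) for $\lambda$. After inverting $\lambda$ if necessary, $\bV^-\ne1$. Put $a=\lambda(t)$ and $\bU=\bG^+$.

The group $\bQ=\bU\bV$ is nilpotent, and it equals $\bU\times\bV^0\times\bV^-$ as a variety. Its proper subgroup $\bU\bV^0$ does not map onto the abelianization of $\bQ$. Since $Q$ is Zariski dense, it therefore has a nontrivial character $\eta$ which is trivial on $UV^0$. The restriction $\eta_V=\eta|_V$ is nontrivial, and it is trivial on $V^+V^0$. Hence $a^n\cdot\eta_V\to1$ in $\widehat V$ as $n\to+\infty$.

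Embed $\bG$ in some $GL_r$ so that $\lambda$ is diagonal. Let $K$ be the intersection of $G$ with a principal congruence subgroup of high level. Then $\eta$ is trivial on $K\cap Q$. By (U3) and the block decomposition of congruence subgroups, $K=K^-K^+$, where $K^+=K\cap U$ and $K^-=K\cap G^0G^-$. Also $a^{-n}K^-a^n\subset K$ for $n\ge0$.

Let $\Pi=\Ind_Q^G\eta$. No modular function intervenes, since $Q$ has finite exponent. Identify functions on $G$ with measures by means of a left Haar measure. The formula
\[
P\phi(g)=\int_Q\phi(gq)\eta(q)\,dq
\]
defines a $G$-equivariant map from $C_c(G)$ to the space of $\Pi$, and $P(\phi*\delta_u)=P\phi$ for $u\in U$. Write $\varepsilon_J$ for the Haar probability measure of a compact group $J$, and put $\xi_n=P(\varepsilon_K*\delta_{a^n})$. These vectors are $K$-fixed, and $\xi_0\ne0$. Since
\[
\varepsilon_K*\delta_{a^{-n}}*\varepsilon_K*\delta_{a^n}=\varepsilon_K*\varepsilon_{a^{-n}K^+a^n}
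\]
and $a^{-n}K^+a^n\subset U$, we have
\begin{equation}\label{back}
\Pi(\varepsilon_K*\delta_{a^{-n}})\,\xi_n=\xi_0\qquad(n\ge0).
\end{equation}
The function $\xi_n$ is supported on $Ka^nQ$. So its spectral measure for $V$ is carried by the compact set $C_n=Ka^n\cdot\eta_V$. The sets $C_n$ do not contain $1$, and they shrink to $\{1\}$. Hence infinitely many of them are pairwise disjoint.

Decompose $\Pi$ as a direct integral of irreducible representations $\pi_x$. For almost every $x$, the components $\xi_{n,x}$ are $K$-fixed, satisfy \eqref{back}, and have spectral measures carried by the sets $C_n$. Choose such an $x$ with $\xi_{0,x}\ne0$. By \eqref{back}, all the $\xi_{n,x}$ are nonzero, and infinitely many of them are pairwise orthogonal. So $\pi_x$ is not admissible, and $G$ is not CCR. \qed

\end{document}
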